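\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{problem}[subsection]{Problem}

\newcommand\Z{\mathbf{Z}}
\newcommand\F{\mathbf{F}}
\newcommand\V{\mathcal{V}}
\newcommand\Sym{\operatorname{Sym}}
\newcommand\Alt{\operatorname{Alt}}

\begin{document}

\title{On conjugacy growth for residually finite groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{20F69 (Primary), 20E26, 20E45, 20E08 (Secondary)}

\begin{abstract}
We construct residually finite groups, both amenable and non-amenable, which have exponential word growth but conjugacy growth at most $\exp(n^{2/3+\varepsilon})$. We also show that, among residually finite amenable groups, exponential conjugacy growth does not pass to subgroups of index two.
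\end{abstract}

\maketitle

This paper takes up questions left open by E.~Breuillard and Y.~de Cornulier \cite{BC} and by V.~Guba and M.~Sapir \cite{GS}.

\section{Introduction}

For a finitely generated group $G$, let $c_G(n)$ be the number of conjugacy classes that meet the ball of radius $n$. Our main result is the following.

\begin{theorem}\label{main}
For every $\beta>2/3$ there is a finitely generated, residually finite, amenable group $G$ of exponential word growth such that
$$c_G(n)\le \exp(n^\beta)\quad\text{for all large }n.$$
There is also a finitely generated, residually finite, non-amenable group satisfying the same bound.
\end{theorem}

As in \cite{BC}, we say that $G$ has \emph{exponential conjugacy growth} if $\liminf\frac1n\log c_G(n)>0$. Exponential word growth implies exponential conjugacy growth for solvable groups \cite{BC}, for linear groups \cite{BCLM}, and for acylindrically hyperbolic groups \cite{HO}. It does not do so in general, as shown by the groups with finitely many conjugacy classes of Ivanov \cite[Theorem 41.2]{Ol} and Osin \cite{Os}, and by the examples of Hull and Osin \cite{HO}. These groups are built by small cancellation. To our knowledge, no residually finite example was known.

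Guba and Sapir conjectured that the implication holds for amenable groups \cite[Conjecture 2.1]{GS}. By Theorem \ref{main}, it fails even if residual finiteness is assumed as well. Our examples are branch groups, given by an explicit action on a rooted tree. Fink \cite{Fi} obtained lower bounds for the conjugacy growth of certain branch groups, and asked about the ratio of word growth to conjugacy growth in that class. Here the ratio is exponential.

Breuillard and Cornulier also asked whether exponential conjugacy growth is inherited by subgroups of finite index. Hull and Osin \cite{HO} gave a counterexample in which the subgroup has two conjugacy classes. We show that the same failure occurs among residually finite amenable groups.

\begin{theorem}\label{index}
For every $\beta>3/4$ there is a finitely generated, residually finite, amenable group of exponential conjugacy growth with a subgroup $G$ of index two such that $c_G(n)\le\exp(n^\beta)$ for all large $n$.
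\end{theorem}

Theorem \ref{main} comes from an embedding theorem. For a finitely generated torsion group $A$, let $\pi_A(n)$ be the largest order of an element of length at most $n$, and let $\nu_A(n)$ be the number of different orders of such elements. Elements of different orders cannot become conjugate in any overgroup, and part (2) below says that this is the only obstruction to destroying exponential conjugacy growth.

\begin{theorem}\label{embed}
Let $A$ be a finitely generated, residually finite torsion group.
\begin{enumerate}
\item Suppose that $A$ is a $p$-group and that $\pi_A$ is polynomially bounded. For every $\beta>2/3$, the group $A$ embeds in a finitely generated residually finite group $G$ with $c_G(n)\le\exp(n^\beta)$ for all large $n$.
\item The group $A$ embeds in a finitely generated residually finite group $G$ that does not have exponential conjugacy growth if and only if $\liminf\frac1n\log\nu_A(n)=0$.
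\end{enumerate}
In both cases $G$ can be taken to be a just infinite torsion branch group, amenable if $A$ is amenable.
\end{theorem}

Combining Theorem \ref{main} with the groups of Bartholdi and Erschler \cite{BE} gives a partial residually finite analogue of the realization theorem of \cite{HO}. Two functions are \emph{equivalent} if each is eventually bounded by the other after a linear rescaling of the variable. Let $\eta\approx2.4675$ be the real root of $X^3-X^2-2X-4$.

\begin{corollary}\label{realize}
Let $f$ be an unbounded nondecreasing function such that $f(2R)\le f(R)^2\le f(\eta R)$ for all large $R$. Then $f$ is equivalent to the conjugacy growth function of a residually finite amenable group of exponential word growth.
\end{corollary}

The construction rests on a fact used by P.~Hall \cite{Ha} for his universal group: in the regular representation of a finite group, elements of equal order become conjugate. We let a torsion group act diagonally on a product of its finite quotients $X_1\times X_2\times\cdots$. We then add an involution which disturbs each $X_k$ at a few points lying far apart. Long words detect the disturbance, and generate $\Alt(X_k)$. A short word, however, is determined up to conjugacy and bounded ambiguity by two integers.

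Groups defined recursively by wreath products with alternating groups go back to P.~M.~Neumann \cite{Ne} and Segal \cite{Se}. Residually finite groups were embedded in branch groups by Kionke and Schesler \cite{KS}. The use of widely separated scales is in the spirit of Kassabov and Pak \cite{KP}. We also need torsion groups whose elements have small order, and we take them from Petschick \cite{Pe}.

Alternating groups have too many conjugacy classes for this method to reach polynomial conjugacy growth. We therefore leave open the residually finite case of the second half of the conjecture of Guba and Sapir.

\begin{problem}
Is every finitely generated residually finite group of polynomially bounded conjugacy growth virtually nilpotent?
\end{problem}

\section{Proof of the main theorems}\label{proofs}

In this section we prove all the results above. The auxiliary statements are proved in the three sections that follow.

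Let $\Gamma$ be a group of permutations of a set $\Omega$, and let $X$ be a finite set. An element $g$ of $\Gamma\wr\Sym(X)$ acts on $X\times\Omega$ by $g(x,\omega)=(g(x),g|_x\,\omega)$. We call $g|_x\in\Gamma$ the \emph{section} of $g$ at $x$. If $x$ lies on a cycle of length $\ell$ of the permutation that $g$ induces on $X$, the \emph{product} of this cycle is $(g^\ell)|_x$. Up to conjugacy it does not depend on the choice of $x$. The \emph{type} of $g$ is the multiset of pairs (length, conjugacy class of the product), taken over all cycles.

\begin{lemma}\label{facts}
\begin{enumerate}
\item Elements of $\Gamma\wr\Sym(X)$ of the same type are conjugate.
\item A conjugacy class of a group meets a subgroup of index $\kappa$ in at most $\kappa$ conjugacy classes of that subgroup.
\item Let $T$ be a finite set and $\Lambda\ge1$. Give the tuple $(\ell,\mu_1,\dots,\mu_J,\tau)$, where $\ell\ge1$ and $\mu_j\ge0$ are integers and $\tau\in T$, the weight $\ell+\sum\mu_j$. The number of multisets of such tuples of total weight at most $\Lambda$ is at most
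$$\exp\big((1+2^{J+1}|T|)\,\Lambda^{(J+1)/(J+2)}\big).$$
\end{enumerate}
\end{lemma}

\begin{lemma}\label{invol}
A finitely generated torsion group $A$ embeds, for some $e$, in a subgroup $\tilde A$ of $A\wr\Sym(e)$ generated by finitely many involutions. There is a constant $K$ such that $\pi_{\tilde A}(n)\le e!\,\pi_A(Kn)^e$ and $\nu_{\tilde A}(n)\le e!\,\nu_A(Kn)^e$.
\end{lemma}

\begin{proof} Both lemmas are proved in Section \ref{aux}.
\end{proof}

\begin{lemma}[cf.\ Petschick \cite{Pe}]\label{small}
For every $\theta>0$ there is an infinite, residually finite, amenable $2$-group $C$, generated by finitely many involutions, such that $\pi_C(n)\le16n^\theta$ for all $n\ge1$. It has elements of arbitrarily large order.
\end{lemma}

\begin{proof} See Section \ref{period}.
\end{proof}

We now describe the construction. Fix $0<\theta<1$ and a group $C$ as in Lemma \ref{small}. Let $A$ be a residually finite torsion group generated by finitely many involutions, and put
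$$H=A\times C\times C.$$
Let $S$ be the union of the generating sets of the three factors. Write $\pi=\pi_H$, $\nu=\nu_H$ and $L(n)=n(\pi(n)+2)$. Fix also a set $\V$ of $J$ symbols. We will take $J=1$ for Theorem \ref{embed} and $J=2$ for Theorem \ref{index}.

For each $k\ge1$ we choose the following data.
\begin{itemize}
\item Two integers $r_k\le R_k$.
\item A finite quotient $H_k=A_k\times C_k\times C_k$ of $H$, and a finite set $I_k$ with a base point $0$. We put $X_k=H_k\times I_k$, and let $H$ act on it by left translations.
\item For each $v\in\V$, an involution $u_{v,k}$ of $X_k$ and points $q_{v,k}(\sigma)\in H_k\times\{0\}$, indexed by $\sigma\in S\cup\{v\}$. The supports of these involutions and these points are pairwise disjoint. We denote by $Q_k$ the set of the points, and by $P_k$ the union of $Q_k$ with the supports.
\end{itemize}
Put $N_k=|X_1|\cdots|X_{k-1}|$. We impose four conditions.
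\begin{enumerate}
\item[(D1)] No nontrivial element of $H$ of length at most $L(r_k)$ dies in $H_k$.
\item[(D2)] No element of $H$ of length at most $L(R_k)$ maps a point of $P_k$ to a different point of $P_k$.
\item[(D3)] The group generated by $H_k$ and the $u_{v,k}$ contains $\Alt(X_k)$. The elements $x^{-1}y$, where $(x,0)$ and $(y,0)$ are exchanged by some $u_{v,k}$, generate $H_k$.
\item[(D4)] $N_k\le\log r_k$, \ $|A_k||P_k|\le\log R_k$, \ and \ $|X_k|\ge10|P_k|$.
\end{enumerate}

\begin{lemma}\label{marks}
Let $A_0$ be a finite quotient of $A$, let $I$ be a finite set with base point $0$, and let $L\ge1$. There is a finite quotient $C_0$ of $C$, injective on any prescribed finite subset of $C$, with the following property. Put $H_0=A_0\times C_0\times C_0$ and $X=H_0\times I$. There are an involution $u$ of $X$, whose support $M$ has $4|S|+2|I|$ points, and a set $Q\subset (H_0\times\{0\})\smallsetminus M$ of $|S|+1$ points, such that:
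\begin{enumerate}
\item[(a)] no element of $H$ of length at most $L$ maps a point of $M\cup Q$ to a different point of $M\cup Q$;
\item[(b)] condition {\rm(D3)} holds for $H_0$ and $u$;
\item[(c)] for $x,y\in M\cup Q$, no element of $C$ of length at most $L$ maps the second $C_0$-coordinate of $y$ to the first $C_0$-coordinate of $x$.
\end{enumerate}
\end{lemma}

\begin{proof} See Section \ref{gen}.
\end{proof}

For $J=1$ this lemma provides the data, level by level. We choose in turn $r_k$, $A_k$, $I_k$ (which determines $|P_k|$) and $R_k$, and then apply the lemma with $L=L(R_k)$. In particular, \emph{$r_k$ can be any sufficiently large integer, chosen after the preceding levels}.

Let $\Omega_k=\prod_{j\ge k}X_j$, viewed as the boundary of a rooted tree. The group $H$ acts diagonally on $\Omega_k$, and by (D1) it acts faithfully. Every section of $h\in H$ is $h$ itself. For $v\in\V$ we define involutions $v_k$ of $\Omega_k=X_k\times\Omega_{k+1}$ recursively: $v_k$ induces $u_{v,k}$ on $X_k$, and
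$$v_k|_x=\begin{cases}s&\text{if }x=q_{v,k}(s)\text{ with }s\in S,\\ v_{k+1}&\text{if }x=q_{v,k}(v),\\ 1&\text{otherwise.}\end{cases}$$
Let $G_k$ be the group generated by $\Sigma_k=S\cup\{v_k:v\in\V\}$, and let $c_k$ be its conjugacy growth function. Our group is $G=G_1$. It contains $A$, and it is residually finite because it acts faithfully on a locally finite rooted tree.

\begin{proposition}\label{full}
The group $G_k$ has index at most $\kappa=2^{|S|+J+1}$ in $W_k=G_{k+1}\wr\Sym(X_k)$. For any $x,y\in X_k$, every element of $G_{k+1}$ is the section at $x$ of an element of $G_k$ mapping $x$ to $y$.
\end{proposition}

\begin{proof} See Section \ref{gen}.
\end{proof}

Since $N_1+\dots+N_{k-1}\le N_k$, it follows that $G$ has index at most $N_k!\,\kappa^{N_k}$ in $G_k\wr\Sym(N_k)$. The sections of a generator are generators or trivial. So the cycle products, in this wreath product, of an element of length $n$ have length at most $N_kn$. Lemma \ref{facts} now gives
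\begin{equation}\label{reduce}
c_1(n)\le (N_k!)^2\,\kappa^{N_k}\,c_k(N_kn)^{N_k}\quad\text{for all }k,n.
\end{equation}

To estimate $c_k$ we use the following normal form. Write $v^f=fv_kf^{-1}$ for $f\in H$ and $v\in\V$. A word of length at most $n$ in $\Sigma_k$, with $m$ letters outside $S$, can be rewritten as
\begin{equation}\label{normal}
g=a\,w_1^{f_1}\cdots w_m^{f_m},\qquad w_i\in\V,\quad a,f_i\in H,\quad |a|,|f_i|\le n.
\end{equation}
The finite set $F=\langle a\rangle\{f_1,\dots,f_m\}$ satisfies
\begin{equation}\label{diam}
|f'^{-1}f|\le L(n)\quad\text{for all }f,f'\in F.
\end{equation}

\begin{proposition}\label{short}
Let $g\in G_k$ be as in \eqref{normal}, with $n\le r_k$. Then $g$ has finite order. Its conjugacy class in $W_k$ is determined by the order of $a$ and by nonnegative integers $(\mu_v)_{v\in\V}$ whose sum is at most $m$.
\end{proposition}

\begin{proof}
Suppose that $fx=f'y$ with $f,f'\in F$ and $x,y\in P_k$. By \eqref{diam} and (D2) we have $x=y$, and then $f=f'$ by (D1). Hence the involutions $v^f$, for $(v,f)\in\V\times F$, have pairwise disjoint supports. They commute, and $av^fa^{-1}=v^{af}$. Together with $a$ they therefore generate a finite group containing $g$.

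Conjugating $g$ by $v^f$ multiplies it on the right by $v^fv^{a^{-1}f}$. So $g$ is conjugate to an element $g'=a\prod_{v}\prod_{f\in E_v}v^f$, where each $E_v\subset F$ meets each coset $\langle a\rangle f$ at most once, and the numbers $\mu_v=|E_v|$ have sum at most $m$.

Let $o$ be the order of $a$. By (D1), all cycles of $a$ on $X_k$ have length $o$. Consider the points $fx$, where $f\in E_v$ and $x$ is either moved by $u_{v,k}$ or equal to some $q_{v,k}(\sigma)$. By the first paragraph, they lie on pairwise distinct cycles of $a$. The cycles of $g'$ are thus the following.
\begin{itemize}
\item For each $f\in E_v$, each transposition of $u_{v,k}$ merges two cycles of $a$ into one of length $2o$, with product $a^{2o}=1$.
\item For each $f\in E_v$, the cycle through $fq_{v,k}(\sigma)$ has length $o$. Its product is conjugate to the section of $v_k$ at $q_{v,k}(\sigma)$.
\item Every other cycle has length $o$ and product $a^o=1$.
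\end{itemize}
So the type of $g'$ depends only on $o$ and $(\mu_v)$.
\end{proof}

For longer words we apply this proposition one level further down.

\begin{proposition}\label{long}
Suppose that $\pi$ is polynomially bounded and that $\nu(n)=n^{o(1)}$. Let $\gamma>(1+\theta)\frac{J+1}{J+2}$. There are constants $D$ and $n_0$, independent of $k$, such that
$$c_k(n)\le\exp(n^\gamma)\quad\text{whenever }n\ge n_0\text{ and }n^D\le r_{k+1}.$$
\end{proposition}

\begin{proof}
Let $g$ be as in \eqref{normal}. Let $\bar F$ be the image of $F$ in $H_k$, and let $o\le\pi(n)$ be the order of the image of $a$. The set $\bar F$ consists of at most $n$ orbits of $a$, each of size $o$. In each of two cases we define a $g$-invariant set $Z\subset X_k$ and give every cycle of $g$ in $Z$ a positive integer label $\ell$.

\emph{Case 1: $n\le R_k$.} By (D2), the map $(f,x)\mapsto fx$ is injective on $\bar F\times P_k$. Put $Z=\bar FQ_k$. On $Z$ the permutation induced by $g$ agrees with $a$. So $Z$ consists of at most $n|Q_k|=nJ(|S|+1)$ cycles of length $o$, which we label $\ell=1$.

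Outside $Z$ every section of $g$ equals $a$, and outside $\bar FP_k$ the permutation agrees with $a$. For $x$ in the support of $u_{v,k}$, the element $g$ maps $fx$ to $afx$ or to $af\,u_{v,k}(x)$, and the choice depends only on $f$ and $v$. So, for a given $v$ and a given orbit of $a$ in $\bar F$, the cycles through these points all have length $o$ or all have length $2o$. Hence the part of the type of $g$ outside $Z$ is determined by $o$, by $J$ integers between $0$ and $n$, and by the classes of $a^o$ and $a^{2o}$ in $G_{k+1}$.

\emph{Case 2: $n>R_k$.} Put $Z=\bar FP_k$, and label each cycle in $Z$ by its length. Since $C$ is a $2$-group, we have $o\le16n^\theta|A_k|$. By (D4),
$$|Z|\le no|P_k|\le16n^{1+\theta}\log n.$$
Every cycle outside $Z$ has length $o$ and product $a^o$.

\smallskip
In both cases the length of a cycle in $Z$ is determined by $o$ and its label. All cycle lengths are bounded by a polynomial in $n$ that does not depend on $k$.

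Compute the sections of $g$ letter by letter from a word of length at most $n$. Each letter contributes at most one letter to each section. A letter $v_k$ contributes $v_{k+1}$ to exactly one section, and no letter outside $S$ arises in any other way. So for a suitable constant $D$ and all $n\ge2$, the cycle products are words of length at most $n^D$, and together they contain at most $n$ letters outside $S$. We may assume that $a^o$ and $a^{2o}$ also have length at most $n^D$.

Now suppose that $n^D\le r_{k+1}$. By Propositions \ref{short} and \ref{full} and Lemma \ref{facts}(2), the $G_{k+1}$-class of each cycle product is specified by a vector $(\mu_v)$ and an element $\tau$ of a fixed set $T$ of size $\kappa\,\nu(n^D)=n^{o(1)}$. The entries of all these vectors add up to at most $n$.

The part of the type of $g$ inside $Z$ is therefore described by $o$ and a multiset of tuples $(\ell,(\mu_v),\tau)$ of total weight $O(n^{1+\theta}\log n)$. For $o$ and the part outside $Z$ there are at most $\pi(n)(n+1)^J|T|^2$ possibilities. By Lemma \ref{facts}(3), the number of types is at most
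$$\exp\big(n^{(1+\theta)\frac{J+1}{J+2}+o(1)}\big),$$
uniformly in $k$. Each type accounts for at most $\kappa$ conjugacy classes of $G_k$.
\end{proof}

\begin{proposition}\label{summary}
The group $G$ is a just infinite torsion branch group.
\begin{enumerate}
\item If $A$ is amenable and each $r_k$ is large enough in terms of $k$ and $N_k$, then $G$ is amenable.
\item If $\pi$ is polynomially bounded and $\nu(n)=n^{o(1)}$, then for every $\beta>(1+\theta)\frac{J+1}{J+2}$ we have $c_G(n)\le\exp(n^\beta)$ for all large $n$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $g\in G$ have length $n$. By (D4), $N_kn\le r_k$ for large $k$. The cycle products of $g$ in $G_k\wr\Sym(N_k)$ then have finite order by Proposition \ref{short}, and so does $g$. By Proposition \ref{full}, $G$ is transitive on every level of the tree and contains a subgroup of finite index of $G_k^{N_k}$. So it is a branch group. A finitely generated torsion branch group is just infinite \cite[Theorem 4]{Gr}.

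(1) Consider the amenable group $\Gamma=(\Z/2)^\V\wr H$ with generating set $S\cup\V$. Every relation of $\Gamma$ of length at most $r_k$ holds in $G_k$. Indeed, in its normal form \eqref{normal} we have $a=1$ and each pair $(w_i,f_i)$ occurs an even number of times, while the factors commute by the proof of Proposition \ref{short}.

Choose $r_k$ so large that $\Gamma$ carries a probability measure, supported in the ball of radius $r_k/2-1$, which each generator moves by at most $1/(kN_k)$ in $\ell^1$-norm. Evaluating words in $G_k$ gives a probability measure $m$ on $G_k$ with the same property. On $G_k\wr\Sym(N_k)$, take the measure for which the permutation is uniform and the sections are independent with law $m$. Each element of $\Sigma_1$ has all its sections in $\Sigma_k\cup\{1\}$, so it moves this measure by at most $1/k$. Since $G$ acts freely on the wreath product, there is a $G$-equivariant map from it to $G$. Pushing the measure forward, we see that $G$ satisfies Reiter's condition.

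(2) Pick $\gamma$ with $(1+\theta)\frac{J+1}{J+2}<\gamma<\beta$, and let $D$ be given by Proposition \ref{long}. For large $n$, let $k$ be least such that $n^{2D}\le r_{k+1}$. Then $k\ge2$ and $N_k\le\log r_k\le2D\log n$. In particular $(N_kn)^D\le r_{k+1}$. By \eqref{reduce},
$$\log c_1(n)\le\log\big((N_k!)^2\kappa^{N_k}\big)+N_k(N_kn)^\gamma\le n^\beta$$
for $n$ large.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{embed}}]
We apply the construction to the group $\tilde A$ of Lemma \ref{invol}, with $J=1$ and $I_k=\{0\}$. This group is residually finite and torsion, and it is amenable if $A$ is. The last assertion of the theorem follows from Proposition \ref{summary}.

(1) Here $\nu_A(n)=O(\log n)$. So $\pi$ is polynomially bounded and $\nu(n)=n^{o(1)}$. Choose $\theta$ with $\frac23(1+\theta)<\beta$ and apply Proposition \ref{summary}(2).

(2) The condition is necessary because conjugate elements have equal orders. If it holds, then $\liminf\frac1n\log\nu(n)=0$ as well. So we may choose $r_k$ with $\log\nu(r_k)\le r_k/(kN_k^2)$. By Propositions \ref{short} and \ref{full}, $c_k(r_k)\le\kappa\,\nu(r_k)(r_k+1)$. Put $n_k=\lfloor r_k/N_k\rfloor$. Since $N_k\le\log r_k$, inequality \eqref{reduce} gives
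$$\log c_1(n_k)\le O\big((\log r_k)^2\big)+\frac{r_k}{kN_k}=o(n_k).$$
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{main}}]
For the amenable example, apply Theorem \ref{embed}(1) to $A=(\Z/2)\wr C$, with $C$ as in Lemma \ref{small}. This is a residually finite amenable $2$-group of exponential growth, and $\pi_A\le2\pi_C$.

For the non-amenable example we use Golod's construction. Take two generators and, for every nontrivial reduced word $w$, the relator $w^{e(w)}$, where $e(w)$ is the least power of $2$ that is at least $K|w|$. For $t=3/4$ and $K$ large we have $1-2t+\sum_{n\ge1}4^nt^{Kn}<0$. So the pro-$2$ completion of this group satisfies the Golod--Shafarevich condition. Let $A$ be the image of the group in that completion. It is a residually finite $2$-group with the same pro-$2$ completion, and $\pi_A(n)\le2Kn$. By a theorem of Ershov \cite{Er}, a finitely generated group with Golod--Shafarevich pro-$p$ completion is not amenable. Theorem \ref{embed}(1) applies again.
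\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{index}}]
Choose $\theta$ with $\frac34(1+\theta)<\beta$. Take $A=(\Z/2)\wr C$ and $\V=\{v,v'\}$. Let $A_k=(\Z/2)\wr B_k$, where the $B_k$ are finite quotients of $C$ that are injective on sufficiently large balls.

Let $(t_i)_{i\in I_k}$ be a list, with repetitions, of elements of $A_k$ of order at most $2$. For $t\in A_k$ with $t^2=1$, put
$$\varphi_k(t)=\#\{(x,i)\in A_k\times I_k:\ txt_i=x\}.$$
This is the order of the centralizer of $t$, multiplied by the number of $i$ such that $t_i$ is conjugate to $t$. We choose the list so that $\varphi_k$ is positive and takes different values on different conjugacy classes.

Choose $R_k$, and obtain $C_k$, $u_{v,k}$ and the points $q_{v,k}(\sigma)$ from Lemma \ref{marks}. Define an involution $z$ of $X_k$ by
$$z(x,c_1,c_2,i)=(xt_i,c_2,c_1,i),$$
and let it act diagonally on each $\Omega_k$. Conjugation by $z$ preserves $H$ and exchanges its two factors $C$, so it preserves $S$. Define the data for $v'$ by
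$$u_{v',k}=zu_{v,k}z,\qquad q_{v',k}(zsz)=zq_{v,k}(s),\qquad q_{v',k}(v')=zq_{v,k}(v).$$
Disjointness and (D2) follow from parts (a) and (c) of Lemma \ref{marks}. So the construction applies with $J=2$. By Proposition \ref{summary}, if the $r_k$ are large then $G$ is amenable and $c_G(n)\le\exp(n^\beta)$ for all large $n$.

We have $v'_k=zv_kz$. Hence $G$ has index at most two in $\hat G=\langle G,z\rangle$, which is again an amenable group of tree automorphisms. It remains to prove that $\hat G$ has exponential conjugacy growth, which also forces $\hat G\ne G$.

View a finite subset $E$ of $C$ as an element $t_E$ of the base group of $A$. The element $zt_E$ fixes exactly $\prod_{j\le k}\varphi_j(t_E)|C_j|$ points of $X_1\times\dots\times X_k$, and every factor is positive. So if $zt_E$ and $zt_{E'}$ are conjugate in $\hat G$, then $\varphi_k(t_E)=\varphi_k(t_{E'})$ for all $k$. Thus $t_E$ and $t_{E'}$ are conjugate in every $A_k$. Taking $k$ large, we conclude that $E'$ is a translate of $E$.

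Consider a geodesic segment of length $n$ in $C$ starting at $1$. It has $2^n$ subsets $E$ containing $1$, and each $t_E$ has length at most $3n+1$. At most $n+1$ of these subsets are translates of any given one. Therefore $c_{\hat G}(3n+2)\ge2^n/(n+1)$.
\end{proof}

\begin{proof}[{\bf Proof of Corollary \ref{realize}}]
By \cite[Theorem A]{BE} and its proof, there are a Grigorchuk group $G_\omega$, acting on the binary tree, and an orbit $Y$ in the boundary with the following properties. The permutational wreath product $W=(\Z/4)\wr_YG_\omega$ is residually finite and amenable, and its word growth is equivalent to $f$. Moreover, some word of length $O(R)$ has an inverted orbit $Y_R\subset Y$ with at least $\log_2f(R)$ points.

All $4^{|Y_R|}$ configurations supported in $Y_R$ have length $O(R)$ in $W$. If two of them are conjugate, they differ by a tree automorphism. An orbit of the automorphism group of the tree contains at most $2^{|Y_R|-1}$ of them. This follows by induction: at the first vertex where $Y_R$ branches, there are at most two ways of matching the two subtrees. So $W$ has at least $f(R)$ conjugacy classes in a ball of radius $O(R)$, and $c_W$ is equivalent to $f$.

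Let $G$ be the amenable group of Theorem \ref{main} with $\beta=0.7<\log2/\log\eta$. Then $c_G(n)\le f(n)$ for large $n$. Since $f(R)^2\le f(\eta R)$, the group $G\times W$ has conjugacy growth equivalent to $f$.
\end{proof}

\section{General facts on wreath products and counting}\label{aux}

\begin{proof}[Proof of Lemma \ref{facts}]
(1) Conjugating by the base group, we can make all sections along a cycle trivial except at one chosen point. The section there can be any prescribed conjugate of the product of the cycle. Two elements of the same type, normalized in this way, are conjugate by a permutation of $X$.

(2) If $x_1,\dots,x_\kappa$ represent the right cosets of the subgroup, then every conjugate of $g$ is conjugate under the subgroup to one of the $x_igx_i^{-1}$.

(3) For $0<x\le1$, the number of multisets is at most $e^{x\Lambda}\prod(1-e^{-xw})^{-1}$. Here the product runs over all tuples and $w$ denotes the weight. The logarithm of this product equals
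$$|T|\sum_{j\ge1}\frac1j\cdot\frac1{e^{jx}-1}\Big(1+\frac1{e^{jx}-1}\Big)^J\le|T|\sum_{j\ge1}\frac1{j^2x}\Big(\frac2x\Big)^J\le\frac{2^{J+1}|T|}{x^{J+1}}.$$
Take $x=\Lambda^{-1/(J+2)}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{invol}]
Let $e\ge3$ be a multiple of the order of the finite group $A/[A,A]$. Let $\tilde A$ be generated by the transpositions of $\Sym(e)$ and their conjugates by $(s,1,\dots,1)$, where $s$ runs over the generators of $A$.

This group contains $(s,s^{-1},1,\dots,1)$ and all its permutations. The commutator of $(s,s^{-1},1,\dots)$ and $(t,1,t^{-1},\dots)$ is $([s,t],1,\dots,1)$. The elements of $\tilde A$ supported in the first coordinate form a normal subgroup of $A$, which therefore contains $[A,A]$. So $\tilde A$ contains every tuple whose product lies in $[A,A]$. In particular it contains the diagonal copy of $A$.

The order of an element of $\tilde A$ is the least common multiple, over its cycles, of the length times the order of the product. There are at most $e$ cycles, and for an element of length $n$ their products have length $O(n)$. Both inequalities follow.
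\end{proof}

\section{The generation argument}\label{gen}

In this section we prove Lemma \ref{marks} and Proposition \ref{full}.

\begin{proof}[{\bf Proof of Lemma \ref{marks}}]
We first choose the points in $H\times I$, one after another. They lie in $H\times\{0\}$, identified with $H$, unless we say otherwise. Identify $C$ with the first of the two factors $C$, and write $\bar x\in C$ for the corresponding coordinate of a point $x$. Call $x$ \emph{new} if $|\bar x|>L+1$ and $|\bar x\bar y^{-1}|>L$ for every previously chosen point $y$. This excludes only finitely many values of $\bar x$. Every point we choose will be new. Since $C$ is a torsion group, if $c\in C$ has large enough order then $c^{\pm1}$ and $c^{\pm2}$ avoid any given finite set.

For each $s\in S$, choose $x,y\in C$ such that $x$ and then $ys$ are new. Next choose $c_s\in C$ of such large order that $xc_s$ and then $yc_s^{-1}$ are new. This is possible because $(xc_s)(yc_s^{-1})^{-1}=xc_s^2y^{-1}$. Let $u$ exchange $x$ with $xc_s$, and $yc_s^{-1}$ with $ys$. The corresponding elements in (D3) are $c_s$ and $c_ss$. As $s$ varies, they generate $H$.

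For each $i\in I\smallsetminus\{0\}$, let $u$ exchange a new point of $C\times\{0\}$ with a new point of $C\times\{i\}$. Let $M_0$ be the set of points chosen so far, and fix $x_0\in M_0\cap(C\times\{0\})$.

Choose $h\in C$ of such large order that $w=h^{-1}x_0$ is new and that $h\bar M_0$ and $h^2\bar M_0$ are disjoint from $\bar M_0$. Then choose $c\in C$, of order greater than $|M_0|+2$, such that $w'=wc$ is new and $h^{\pm1}w'\notin\bar M_0\cup\{w\}$. Let $u$ exchange $w$ and $w'$, and put $M=M_0\cup\{w,w'\}$. By construction, the only solution of $h\bar x=\bar y$ with $x,y\in M$ is $(x,y)=(w,x_0)$. Finally, let $Q$ consist of $|S|+1$ further new points of $C$.

These choices involve finitely many inequalities in $C$. Take a finite quotient $C_0$ which preserves all of them, preserves the order of $c$, and is injective on the prescribed set. We keep the same names for the images in $X$. Property (a) is immediate. Property (c) holds because the second $C$-coordinate of every chosen point has length at most $1$.

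It remains to show that the transitive group $\Gamma=\langle H_0,u\rangle$ contains $\Alt(X)$. The supports of $u$ and $huh^{-1}$ meet exactly in $x_0$. So their commutator is a $3$-cycle, with support $\{x_0,u(x_0),hw'\}$, and $hw'=x_0c$. The $3$-cycles of $\Gamma$ generate a normal subgroup. Like any group generated by $3$-cycles, it is the product of the alternating groups on its orbits.

These orbits form a system of blocks for $\Gamma$. Their traces on $H_0\times\{0\}$ are the left cosets of a subgroup $B$ of $H_0$, and $c\in B$. Hence every block has more than $|M|$ points. It therefore contains a fixed point of $u$ and is preserved by $u$. It follows that $B$ contains every $c_s$ and $c_ss$, so $B=H_0$. The block containing $H_0\times\{0\}$ is then invariant under both $H_0$ and $u$, and so equals $X$.
\end{proof}

\begin{proof}[{\bf Proof of Proposition \ref{full}}]
We drop the index $k$ from $X$, $P$, $Q$ and the $u_v$, and write $\Gamma=G_{k+1}$.

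Let $E\le\Gamma$ be the group of sections at $(1,0)$ of the elements of $G_k$ that fix $(1,0)$. Suppose that $u_v$ exchanges $(x,0)$ and $(y,0)$, and let $\tilde x,\tilde y\in H$ be arbitrary lifts of $x,y$. Then $\tilde x^{-1}v_k\tilde y$ fixes $(1,0)$ and has section $\tilde x^{-1}\tilde y$ there. By (D3), $E$ contains $H$. A conjugate of $v_k$ by a suitable element of $H$ fixes $(1,0)$, and its section there is an $H$-conjugate of $v_{k+1}$. Hence $E=\Gamma$. Since $G_k$ is transitive on $X$, the second assertion of the proposition follows.

Let $K=G_k\cap\Gamma^X$. For $v\in\V$, use (D3) to choose $g\in G_k$ that fixes every point of the support of $u_v$ and moves $Q$ off $P$. Then $(gv_kg^{-1})v_k$ lies in $K$ and is supported in $P\cup g(Q)$. Its section at $g(q_{v,k}(\sigma))$ is conjugate to the section of $v_k$ at $q_{v,k}(\sigma)$. By the second assertion, we can conjugate these elements to obtain, for every $\sigma\in\Sigma_{k+1}$ and $x\in X$, an element $t_{\sigma,x}\in K$ with section $\sigma$ at $x$ and with at most $2|P|$ nontrivial sections.

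In particular, $K$ projects onto each factor $\Gamma$. So every even permutation fixing $x$ is induced by an element of $G_k$ with trivial section at $x$. As $|X|\ge10|P|$, we can conjugate $t_{\sigma',x}$ by such an element so that its support meets that of $t_{\sigma,x}$ only in $x$. The commutator of the two then has section $[\sigma,\sigma']$ at $x$ and is trivial elsewhere. The elements of $K$ supported at $x$ form a normal subgroup of $\Gamma$. Therefore $K$ contains $[\Gamma,\Gamma]^X$.

Modulo $[\Gamma,\Gamma]^X$, the group $K$ is a submodule of $(\Gamma^{\rm ab})^X$ under $\Alt(X)$. Take two points $y,y'$ outside the support of $t_{\sigma,x}$. Applying the $3$-cycle $(x\,y\,y')$ to $t_{\sigma,x}$ and subtracting gives the vector equal to $\sigma$ at $y$, to $-\sigma$ at $x$, and to zero elsewhere. By double transitivity, $K$ contains the group $K_0$ of all tuples whose sum in $\Gamma^{\rm ab}$ is zero.

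Finally, $W_k/K_0=\Gamma^{\rm ab}\times\Sym(X)$, and the image of $G_k$ in this group has derived subgroup $\Alt(X)$. So the index of $G_k$ is at most $2|\Gamma^{\rm ab}|$. This is at most $\kappa$, because $\Gamma$ is generated by $|S|+J$ involutions.
\end{proof}

\section{Torsion groups with elements of small order}\label{period}

The groups below are of the kind introduced in \cite{Pe}. We include the short proof of the estimate we need.

\begin{proof}[{\bf Proof of Lemma \ref{small}}]
Let $r\ge10$ and $V=\F_2^r$, with basis $e_1,\dots,e_r$. Put $f_i=\sum_{j\ne i}e_j$, which is at Hamming distance $r-1$ from $0$. Let $V$ act on words over the alphabet $V$ by translating the first letter. Let $b$ be the involution that fixes the first letter and has section $b$ at $0$, section $e_i$ at $f_i$, and trivial sections elsewhere. Put $C=\langle e_1,\dots,e_r,b\rangle$.

The group $C$ is residually finite. It is infinite, because taking the section at $0$ maps the stabilizer of the first level, a proper subgroup, onto $C$. It is generated by a finite automaton whose states have boundedly many nontrivial sections on each level. Such groups are amenable by \cite{BKN}.

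Let $g$ be given by a word with $p$ letters from $\{e_1,\dots,e_r\}$ and $q$ letters $b$. Then $g^2$ fixes the first level. Its section at $x$ is read off from the trajectory of $x$ in $V$, which has $2p$ steps. A letter $b$ contributes $b$ when the trajectory is at $0$, and contributes $e_i$ when it is at $f_i$. Cancel adjacent letters $b$ in the resulting word. Between two surviving letters $b$, the trajectory travels from $0$ to some $f_i$ and back. So the letter counts $p',q'$ of the section satisfy
$$p'\le2q,\qquad q'\le1+\frac p{r-1}.$$

Put $\lambda=2/(r-1)$. Applying these inequalities twice, we find that $g^4$ fixes the second level and that its sections there satisfy $p''\le2+\lambda p$. Hence $p''-4\le\lambda(p-4)$. Suppose that $g$ has length at most $n$, and put $j=\lfloor\log n/\log\lambda^{-1}\rfloor+1$. Then $g^{4^j}$ fixes level $2j$, and its sections there are words with $p\le4$.

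For a word with $p\le4$, each trajectory has at most $8<r-1$ steps, so it cannot visit both $0$ and some $f_i$. The sections of the square of such a word lie in $V\cup\langle b\rangle$, and its fourth power is trivial. Therefore the order of $g$ divides
$$4^{j+1}\le16\,n^{\log4/\log\lambda^{-1}}.$$
The exponent is less than $\theta$ when $r$ is large. Finally, $C$ has unbounded exponent by the solution of the restricted Burnside problem for $2$-groups \cite{Ze}.
\end{proof}

\end{document}
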